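\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ii}{\mathbf i}
\renewcommand{\d}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\sH}{\mathsf H}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sA}{\mathsf A}
\newcommand{\sJ}{\mathsf J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\bq}{\mathbf q}
\renewcommand{\Re}{\operatorname{Re}}
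\DeclareMathOperator{\Cov}{Cov}

\title{Long-time correlations of the Dyson Brownian motion at every $\beta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the long-time behavior of the correlation functions of the stationary Dyson Brownian motion on the circle, for every $\beta>0$ and uniformly in the number of particles. The answer confirms Haldane's harmonic fluid (Luttinger liquid) prediction: at well separated times the density acts as the gradient of a Gaussian free field plus a series of imaginary exponentials of this field. We prove this for each term of the series and for any number of times, with explicit amplitudes. Two-time correlations of arbitrary local observables obey the same law. In particular, local events decorrelate at the sharp rate $t^{-\min(2,4/\beta)}$. The proof takes the polynomial diagonalization of a random walk with inverse square jumps, found by Gorin and Kleptsyn at $\beta=\infty$, and carries it over to finite $\beta$.
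\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations}
Put $N$ particles $X_1,\dots,X_N$ on the circle $\mathbb R/N\mathbb Z$, so that their mean spacing is $1$, and write $z_j=\exp(2\pi\ii X_j/N)$. The circular $\beta$ ensemble is the probability measure with density proportional to
\begin{equation}\label{eq_CbE}
 \prod_{1\le i<j\le N}|z_i-z_j|^\beta .
\end{equation}
For $\beta=1,2,4$ it is the law of the eigenvalues of a random unitary matrix, and for general $\beta>0$ it is a log-gas at inverse temperature $\beta$. Dyson \cite{Dy} equipped it with the reversible dynamics
\begin{equation}\label{eq_DBM}
 \d X_j=\sum_{i\ne j}\frac{\pi}{N}\cot\frac{\pi(X_j-X_i)}{N}\,\d t+\sqrt{\frac2\beta}\,\d W_j,\qquad j=1,\dots,N,
\end{equation}
which is well posed for all $\beta>0$, see \cite{CL}. We always run \eqref{eq_DBM} in equilibrium. Suppose that $N$ is very large, that we observe a window of bounded length, and that we observe it again after a long time $t$. How much of the first picture survives in the second?

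Physics offers a precise answer. The generator of \eqref{eq_DBM} is conjugate to the Calogero--Sutherland Hamiltonian \cite{Su}, so the multi-time correlations of \eqref{eq_DBM} are ground state correlations of a quantum fluid in imaginary time. Haldane \cite{Hal} proposed in 1981 that at large separations all such one-dimensional fluids are governed by a free field; see \cite{KY} for the present model. In our normalization the prediction for the particle density reads
\begin{equation}\label{eq_Haldane}
 \rho(x,t)\approx 1+\frac1{2\pi}\partial_x\phi(w)+\sum_{q\ne0}A_q :\!e^{-\ii q(2\pi x+\phi(w))}\!:\,,\qquad w=x+\ii\pi t .
\end{equation}
Here $\phi$ is a Gaussian field with covariance $-\frac4\beta\ln|2\pi(w-w')|$, the colons denote Wick ordering, and $A_q$ are constants. The gradient term describes the hydrodynamic fluctuations. The exponentials record what is left of the crystal into which the gas freezes at $\beta=\infty$. Central limit theorems do not see them, yet for $\beta>2$ they should dominate the correlations.

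In this text we prove \eqref{eq_Haldane} at distinct times, term by term and for every $\beta>0$.

\subsection{Space-time correlations and asymptotics}
We set
$$
 \alpha=\frac2\beta,\qquad Z=(-1)^{N-1}z_1\cdots z_N,\qquad \zeta(w)=\frac N\pi\sin\frac{\pi w}{N},
$$
and we identify the circle with $(-\frac N2,\frac N2]$. Note that $\zeta(w)\to w$ as $N\to\infty$.

\begin{definition}
Fix an integer $R\ge2$. A \emph{local observable} is a real measurable symmetric function $F(X_1,\dots,X_N)$ which depends only on the particles in $[-R,R]$ and satisfies $|F|\le(1+\mathcal N_R)^R$, where $\mathcal N_R$ is the number of these particles. An \emph{observable} is either a local observable or the density $\rho=\sum_j\delta(X_j)$. We write $F(x,t)$ for the value of $F$ on the configuration $\{X_j(t)-x\}$.
\end{definition}

Correlations of $\rho$ at distinct times are continuous functions of the positions, see Section \ref{Section_reduction}. The \emph{amplitudes} of a local observable are the one-time averages
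\begin{equation}\label{eq_amplitudes}
 c_q(F)=N^{\alpha q^2}\,\E\bigl[F Z^{-q}\bigr]\quad (q\ne0),\qquad
 c_0(F)=\frac{\d}{\d\lambda}\,\E F\Bigl(\frac{X_1}\lambda,\dots,\frac{X_N}\lambda\Bigr)\Big|_{\lambda=1}.
\end{equation}
For the density we put $c_q(\rho)=A_q$, where
\begin{equation}\label{eq_Aq}
 A_0=1,\qquad A_q=\frac{\prod_{j=1}^{|q|}\Gamma(1+\alpha j)}{\prod_{j=1}^{|q|-1}\Gamma(1-\alpha j)}\quad(q\ne0).
\end{equation}
Throughout the paper, constants may depend on $\beta$, $R$, and the parameters fixed at the start of a statement. They never depend on $N$, on positions and times, or on the observables. We assume that $N$ exceeds such a constant.

\begin{theorem}\label{Theorem_two}
Fix $\beta>0$ and $\eps>0$. For all observables $F,G$, all $x$, and all $1\le t\le N$ we have, with $\zeta=\zeta(x+\ii\pi t)$,
\begin{multline}\label{eq_two}
 \Cov\bigl(F(0,0),G(x,t)\bigr)=-\frac{c_0(F)c_0(G)}{\beta\pi^2}\Re\frac1{\zeta^2}
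 +\frac{2\Re\bigl(c_1(F)\overline{c_1(G)}\,e^{2\pi\ii x}\bigr)}{|2\pi\zeta|^{4/\beta}}\\
 +O\Bigl(t^{-\min\left(3,\;1+\frac4\beta,\;\frac{16}\beta\right)+\eps}\Bigr).
\end{multline}
\end{theorem}

The two main terms trade places at $\beta=2$, and this determines the speed of mixing.

\begin{corollary}\label{Corollary_mixing}
Fix $\beta>0$ and $r>0$. There are $c,C>0$ such that for $1\le t\le N$
$$
 c\,t^{-\min(2,4/\beta)}\le\sup_{A,B}\bigl|\P\bigl(X(0)\in A,\,X(t)\in B\bigr)-\P(A)\P(B)\bigr|\le C\,t^{-\min(2,4/\beta)},
$$
where $A$ and $B$ run over all events determined by the unlabeled particles in $[-r,r]$.
\end{corollary}

\begin{example}
For $\beta=2$ and $N=\infty$ the extended sine kernel \cite{Sp1} gives
$$
 \Cov\bigl(\rho(0,0),\rho(0,t)\bigr)=\frac1{\pi^2}\int_0^\pi e^{t\xi^2/2}\,\d\xi\int_\pi^\infty e^{-t\xi^2/2}\,\d\xi\sim\frac1{\pi^4t^2}.
$$
Each of the two main terms of \eqref{eq_two} contributes one half of this value.
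\end{example}

The terms of \eqref{eq_Haldane} have different sizes, so one of them can be hidden under the corrections to another. We separate them by their frequencies in $x$. Fix a smooth function $\omega$ which equals $1$ on $[-\frac13,\frac13]$, vanishes outside $[-\frac23,\frac23]$, and satisfies $\sum_{q\in\mathbb Z}\omega(\xi-q)=1$. Write $\omega(\xi)=\int\Omega(y)e^{-2\pi\ii\xi y}\,\d y$. The $q$th \emph{harmonic} of an observable is
\begin{equation}\label{eq_harmonic}
 F^{[q]}(x,t)=\int_{\mathbb R}\Omega(y)e^{2\pi\ii qy}\bigl(F(x+y,t)-\E F\bigr)\,\d y .
\end{equation}

Next we spell out the Gaussian side of \eqref{eq_Haldane}. Take points $w_j=x_j+\ii\pi t_j$ and integers $\bq=(q_1,\dots,q_k)$, and let $I_0=\{j:q_j=0\}$. If $\sum q_j\ne0$, we set $\mathcal W_{\bq}=0$. Otherwise $\mathcal W_{\bq}$ is the coefficient of $\prod_{j\in I_0}y_j$ in
\begin{equation}\label{eq_W}
 \exp\Bigl(2\alpha\sum_{i<j}\mathcal D_i\mathcal D_j\ln\bigl|2\pi\zeta(w_j-w_i)\bigr|\Bigr),\qquad
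 \mathcal D_j=\begin{cases}q_j,& j\notin I_0,\\[2pt] \dfrac{\ii y_j}{2\pi}\dfrac{\partial}{\partial x_j},& j\in I_0.\end{cases}
\end{equation}
When $I_0$ is empty this is just $\prod_{i<j}|2\pi\zeta(w_j-w_i)|^{4q_iq_j/\beta}$. We put $\Delta(\bq)=\alpha\sum_jq_j^2+|I_0|$.

\begin{theorem}\label{Theorem_main}
Fix $\beta>0$, $\eps>0$, $k\ge2$, $\Theta\ge1$, and $\bq\in\mathbb Z^k$. Let $1\le T\le N$, and suppose that
$$
 T\le t_{j+1}-t_j\le\Theta T,\qquad |x_i-x_j|\le\Theta T .
$$
For $k=2$ the condition on the positions can be dropped. Let $F_1,\dots,F_k$ be observables, where $F_j=\rho$ whenever $q_j=0$ and $1<j<k$. Then the amplitudes $c_{q_j}(F_j)$ are $O(1)$, and
\begin{equation}\label{eq_main}
 \E\prod_{j=1}^kF_j^{[q_j]}(x_j,t_j)=\mathcal W_{\bq}\prod_{j=1}^kc_{q_j}(F_j)\,e^{-2\pi\ii q_jx_j}+O\bigl(T^{-\Delta(\bq)-1+\eps}\bigr).
\end{equation}
Moreover, for each fixed $Q\ge1$ and arbitrary observables,
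\begin{equation}\label{eq_tail}
 \E\prod_{j=1}^k\bigl(F_j(x_j,t_j)-\E F_j\bigr)=\sum_{|q_1|,\dots,|q_k|<Q}\E\prod_{j=1}^kF_j^{[q_j]}(x_j,t_j)+O\bigl(T^{-\alpha Q^2+\eps}\bigr).
\end{equation}
\end{theorem}

\begin{remark}
We have $\mathcal W_{\bq}=O(T^{-\Delta(\bq)})$, so the error in \eqref{eq_main} gains almost a full power of $T$. Taking all $F_j$ equal to $\rho$, we obtain every harmonic of every multi-time correlation function of the density. This is the precise meaning of \eqref{eq_Haldane}. For irrational $\beta$ none of the $A_q$ vanishes.
\end{remark}

\begin{remark}
All estimates are uniform in $N$. Hence they hold for every limit point of the correlation functions as $N\to\infty$, with $\zeta(w)$ replaced by $w$. They also cover $T\asymp N$, where the field $\phi$ lives on a cylinder.
\end{remark}

\subsection{Comparison to previous results}
At $\beta=2$ the process is determinantal in space-time, and the asymptotics can be read from its kernel \cite{Sp1}. The recent description of a tagged particle in \cite{OS} also belongs to this case. The two-time correlation of the density was computed for $\beta=1,2,4$ in \cite{SLA}. The closest predecessors of our results are \cite{Ha,LPS}. For \emph{rational} $\beta$ these papers express the $N=\infty$ two-point function of the density as a multiple integral, and \cite{Ha} extracts Haldane's exponents from it. The dimension of the integral is the sum of the numerator and the denominator of $\beta/2$. The derivation needs the expansion of the density in eigenfunctions, and it does not cover other observables or more than two times.

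The values \eqref{eq_Aq} are not new. They were obtained by replicas in \cite{GaK}, and from finite-size matrix elements, assuming the Luttinger liquid picture, in \cite{SPCI}. Our definition \eqref{eq_amplitudes} follows the latter paper.

For general $\beta$, the rigorous results on the fluctuations of the dynamics that we know of are central limit theorems for macroscopic or mesoscopic linear statistics, such as \cite{Sp2,HL}. They correspond to the gradient term of \eqref{eq_Haldane}. Much more has been achieved recently at a \emph{single} time, where the $N=\infty$ limit of \eqref{eq_CbE} is the Sine$_\beta$ process. Its correlations were bounded in \cite{QV,DM}, and its tail triviality was proved in \cite{AS}. Assiotis \cite{As} found the leading asymptotics of its pair correlation on both sides of $\beta=2$, including the oscillatory coefficient. Theorem \ref{Theorem_two} shows that the same transition takes place in time. Away from log-gases, Luttinger liquid exponents have been established by renormalization for weakly interacting fermions, see \cite{BFM}. No small parameter of this kind is present here.

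To our knowledge, Theorem \ref{Theorem_two} is new for the density when $\beta$ is irrational. Corollary \ref{Corollary_mixing}, and Theorem \ref{Theorem_main} with $k\ge3$, are new for all $\beta$ other than $1,2,4$.

\subsection{Universality}
In \eqref{eq_main} an observable enters each harmonic only through one number. Thus the indicator of a gap, the number of particles in an interval, and the density at a point all relax by the same laws. We expect universality with respect to the model as well, for instance in the bulk of the Dyson Brownian motion on the line with a confining potential, but we do not prove it.

Two restrictions in Theorem \ref{Theorem_main} come from the method. The times have to be separated, so we say nothing about equal-time correlations. Also, the zeroth harmonic of a general local observable is treated only at the first and at the last time.

\subsection{Our methods}
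We start from an idea of Gorin and Kleptsyn \cite{GK}. They write the fluctuations of the $\beta=\infty$ ensembles through a random walk on the roots of Hermite polynomials, whose jumps have inverse square probabilities. They then observe that this walk preserves the degree of a polynomial, and that the orthogonal polynomials of the counting measure on the roots diagonalize it.

At finite $\beta$ a walk with the same jumps transports the gradient of an observable along \eqref{eq_DBM}. This is the Helffer--Sj\"ostrand representation \cite{HS}, brought to log-gases in \cite{EY}; its action on resolvents was exploited in \cite{Bo}. The sites of the walk are now random, and they move. Nevertheless, both observations of \cite{GK} have counterparts. The walk still preserves polynomials (Proposition \ref{Proposition_preservation}). The monomials $z^n$ are almost orthogonal for the counting measure on the particles, even when their coefficients are allowed to depend on the configuration (Proposition \ref{Proposition_orthogonality}). Together these facts diagonalize the walk up to a relative error of order $1/t$.

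The exponents then have a simple heuristic explanation. For a local observable the walk starts near the origin. After time $t$ the gradient is therefore its total mass times a Cauchy density of width $\pi t$. The total mass is the derivative with respect to a rotation of the circle, which multiplies the $q$th harmonic by about $2\pi\ii q$. The squared Cauchy density has integral $1/(2\pi^2t)$. Hence the variance $v(t)$ of the $q$th harmonic, evolved by the semigroup, should satisfy
$$
 v'(t)\approx-\alpha(2\pi q)^2\,\frac{v(t)}{2\pi^2t}=-\frac{4q^2}{\beta}\,\frac{v(t)}t .
$$
We make this computation rigorous twice. In Section \ref{Section_local} we integrate it forward from $t\asymp1$ and get upper bounds. In Section \ref{Section_proofs} we integrate its multi-time version backward from $t\gg N$, where the correlations factorize, and get the asymptotics with the amplitudes.

Some of the other ingredients have a history. Lemma \ref{Lemma_local_law} is a weighted form of the local law, derived from the loop equation in the spirit of \cite{Jo,BMP}. The formulas of Section \ref{Section_walk} are close to the collective field description of \cite{AMOS}. The differential equations of Section \ref{Section_proofs} are approximate Knizhnik--Zamolodchikov equations \cite{KZ} for a free field.

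\section{Laurent polynomials and the circular ensemble}\label{Section_polynomials}

In this section we describe the slowly decaying modes of \eqref{eq_DBM} and prove the near orthogonality of monomials.

\subsection{Spectral decomposition}
Let $L^2$ be the space of symmetric functions which are square integrable with respect to \eqref{eq_CbE}, with $\langle h,g\rangle=\E[\bar hg]$. Put $D_j=z_j\frac{\partial}{\partial z_j}$ and $p_n=\sum_jz_j^n$. The generator of \eqref{eq_DBM} is $-\frac{2\pi^2}N\sH$, where
\begin{equation}\label{eq_H}
 \sH=\frac\alpha N\sum_jD_j^2+\frac1N\sum_{i<j}\frac{z_i+z_j}{z_i-z_j}(D_i-D_j),\qquad
 \langle h,\sH g\rangle=\frac\alpha N\sum_j\E\bigl[\overline{D_jh}\,D_jg\bigr].
\end{equation}

We use the following standard facts, see \cite[Chapter VI]{Mac} and \cite[Chapters 11 and 12]{Fo}. To each $\kappa=(\kappa_1\ge\dots\ge\kappa_N)\in\mathbb Z^N$ corresponds a symmetric Laurent polynomial $\sJ_\kappa$, the monic Jack polynomial with parameter $\alpha$. It contains $z^\kappa$ with coefficient $1$, and the exponents of all its monomials lie in the convex hull of the permutations of $\kappa$. Adding $1$ to every $\kappa_i$ multiplies $\sJ_\kappa$ by $z_1\cdots z_N$. These polynomials form an orthogonal basis of $L^2$, and
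\begin{equation}\label{eq_energy}
 \sH\sJ_\kappa=\sE(\kappa)\sJ_\kappa,\qquad \sE(\kappa)=\frac\alpha N\sum_i\kappa_i^2+\frac1N\sum_{i<j}|\kappa_i-\kappa_j| .
\end{equation}
By It\^o's formula, the transition operator of \eqref{eq_DBM} is $P_t=\exp(-2\pi^2t\,\sH/N)$.

If $\Phi$ is a convex symmetric function on $\mathbb R^N$, then by triangularity the $\sJ_\kappa$ with $\Phi(\kappa)\le a$ span exactly the symmetric Laurent polynomials all of whose exponents satisfy $\Phi\le a$. We apply this to $|\kappa|_1=\sum|\kappa_i|$.

\begin{definition}
$V_K$ is the span of the $\sJ_\kappa$ with $|\kappa|_1\le K$, and $\Pi_K$ is the orthogonal projection onto $V_K$.
\end{definition}

Inclusion--exclusion shows that $V_K$ is also the span of the products $p_{n_1}\cdots p_{n_r}$ with $\sum|n_i|\le K$. A vector with $|\kappa|_1=d$ has at least $N-d$ zero coordinates. Hence
\begin{equation}\label{eq_energy_bounds}
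 \sE(\kappa)\le d+\frac{\alpha d^2}N,\qquad\text{and}\qquad \sE(\kappa)\ge\frac d2\quad\text{if }d\le\frac N2 .
\end{equation}
For an arbitrary $\kappa$ let $m=\kappa_{\lceil N/2\rceil}$. This median minimizes $\sum_i|\kappa_i-m|$, and at least half of the coordinates have $|\kappa_i|\ge|m|$. Therefore
\begin{equation}\label{eq_median}
 \sE(\kappa)\ge\frac12\sum_i|\kappa_i-m|+\frac\alpha2m^2 .
\end{equation}
Thus the slow modes lie in the spaces $Z^mV_K$ with $K\ll N$.

\subsection{Integration by parts}
We introduce the Fourier coefficients of the gradient,
$$
 \Lambda_n=\frac1N\sum_jz_j^{-n}D_j,\qquad \xi_n=\frac{2\pi n}N .
$$
The operator $\Lambda_0$ acts on $\sJ_\kappa$ by $\frac1N\sum\kappa_i$, so its norm on $V_K$ is at most $K/N$. It generates the rotations $U_x=e^{-2\pi\ii x\Lambda_0}$, which replace each $X_j$ by $X_j-x$. From \eqref{eq_energy} we get
\begin{equation}\label{eq_boost}
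 Z^{-m}\sH Z^m=\sH+2\alpha m\Lambda_0+\alpha m^2 .
\end{equation}

We have $D_j\ln|z_j-z_i|^2=\frac{z_j+z_i}{z_j-z_i}$, and for $n\ge1$ symmetrization gives
$$
 \sum_{j}\sum_{i\ne j}z_j^n\,\frac{z_j+z_i}{z_j-z_i}=(N-n)p_n+\sum_{l=1}^{n-1}p_lp_{n-l}.
$$
The density \eqref{eq_CbE} is absolutely continuous in each variable for all $\beta>0$. Integrating by parts, we find for smooth $f$
\begin{equation}\label{eq_loop}
 \alpha\,\E\sum_jz_j^nD_jf=-\E[B_nf],\qquad B_n=\bigl(N+(\alpha-1)n\bigr)p_n+\sum_{l=1}^{n-1}p_lp_{n-l}.
\end{equation}
With $B_0=0$ and $B_{-n}=-\overline{B_n}$, the first identity holds for all $n\in\mathbb Z$. The same computation yields
\begin{equation}\label{eq_adjoint}
 \Lambda_n^*=\Lambda_{-n}+\frac{B_n}{\alpha N},\qquad \sH p_n=\frac nNB_n .
\end{equation}
In particular, both $\Lambda_n$ and $\Lambda_n^*$ map $V_K$ into $V_{K+|n|}$.

\begin{lemma}\label{Lemma_local_law}
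Let $K\ge1$, $|w|=e^{-1/K}$, and $M(w)=\frac1N\sum_{n\ge1}p_nw^n$. For each smooth symmetric $h$,
$$
 \|M(w)h\|\le\frac CN\Bigl(K\|h\|+\sqrt K\,\|\sH^{1/2}h\|\Bigr).
$$
\end{lemma}
\begin{proof}
Put $v_j=\frac{wz_j}{1-wz_j}$, so that $M=\frac1N\sum v_j$. We multiply \eqref{eq_loop} by $w^n$ and sum over $n\ge1$:
\begin{equation}\label{eq_loop_w}
 N^2\,\E\bigl[fM(1+M)\bigr]=-\alpha\,\E\sum_jv_jD_jf-(\alpha-1)\,\E\Bigl[f\sum_jv_j(1+v_j)\Bigr].
\end{equation}
Since $\Re(1+2M)=\frac1N\sum_j\frac{1-|w|^2}{|1-wz_j|^2}$ is positive, we have
$$
 |1+M|\ge\max\bigl(\tfrac12,|M|\bigr),\qquad \sum_j|1-wz_j|^{-2}\le CKN|1+M| .
$$
Also $|v_j|\le|1-wz_j|^{-1}\le CK$ and $|D_j\bar M|=|D_jM|\le\frac1N|1-wz_j|^{-2}$. Take $f=|h|^2\bar M/(1+M)$. The listed bounds give
\begin{gather*}
 \sum_j|v_jD_jf|\le CK^2|h|^2+C\sqrt{KN}\,|Mh|\Bigl(\sum_j|D_jh|^2\Bigr)^{1/2},\\
 |f|\sum_j|v_j(1+v_j)|\le CKN\,|Mh|\,|h| .
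\end{gather*}
By \eqref{eq_loop_w} and \eqref{eq_H}, the number $a=N\|Mh\|$ satisfies
$$
 a^2\le CK^2\|h\|^2+Ca\bigl(\sqrt K\|\sH^{1/2}h\|+K\|h\|\bigr),
$$
and the lemma follows.
\end{proof}

\subsection{Near orthogonality of monomials}
The Gram matrix of the monomials $z^n$ for the normalized counting measure on the particles has entries $p_{n-l}/N$. We show that it is close to the identity when it acts on sequences of slow functions. For a finite sequence we write $\|(g_n)\|^2=\sum_n\|g_n\|^2$.

\begin{proposition}\label{Proposition_orthogonality}
Let $1\le K\le N$ and $g_n\in V_K$ for $|n|\le K$. Then, with $l$ running over $|l|\le K$,
$$
 \Bigl\|\Bigl(\frac1N\sum_{n>l}p_{n-l}\,g_n\Bigr)\Bigr\|+\Bigl\|\Bigl(\frac1N\sum_{n<l}p_{n-l}\,g_n\Bigr)\Bigr\|\le C_0\frac KN\,\|(g_n)\| .
$$
\end{proposition}
\begin{proof}
The first sequence consists of the coefficients of $w^{-l}$ in $M(w)h_w$, where $h_w=\sum_ng_nw^{-n}\in V_K$. For $|w|=e^{-1/K}$, Lemma \ref{Lemma_local_law} and \eqref{eq_energy_bounds} give $\|M(w)h_w\|\le C\frac KN\|h_w\|$. We square this inequality, average it over the circle $|w|=e^{-1/K}$, and apply Parseval's identity on both sides. The weights $|w|^{-l}$ and $|w|^{-n}$ lie between $e^{-1}$ and $e$. For the second sequence we use the coefficients of $\bar w^l$ in $\overline{M(w)}\sum_ng_n\bar w^n$.
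\end{proof}

For a function $f$ on the circle we write $S_f=\sum_jf(X_j)$.

\begin{corollary}\label{Corollary_density}
Let $1\le K\le N$ and $g\in V_K$. Then
$$
 \sum_{0<|n|\le K}\Bigl\|\frac{p_n}Ng\Bigr\|^2\le C\frac{K^2}{N^2}\|g\|^2,\qquad
 \bigl\|\Pi_K(S_f-\E S_f)\Pi_K\bigr\|\le C\frac KN\int|f| .
$$
\end{corollary}
\begin{proof}
For the first bound take $g_0=g$ and $g_n=0$ for $n\ne0$. For the second, split $g,h\in V_K$ into their homogeneous components $g_n,h_n$ of degree $-n$. We have $S_f=\frac1N\sum_lp_l\int f(x)e^{-\ii\xi_lx}\,\d x$, and components of different degrees are orthogonal. Hence
$$
 \langle h,(S_f-\E S_f)g\rangle=\int f(x)\sum_{n\ne l}\Bigl\langle e^{-\ii\xi_lx}h_l,\ \frac{p_{n-l}}N\,e^{-\ii\xi_nx}g_n\Bigr\rangle\,\d x ,
$$
and Proposition \ref{Proposition_orthogonality} applies for each $x$.
\end{proof}

We fix $c_*\in(0,\frac1{10})$ such that $C_0c_*\le\frac12$.

\section{The jumping process at finite $\beta$}\label{Section_walk}

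Here we introduce the random walk on the particles and diagonalize it on the slow modes.

\subsection{Preservation of polynomials}
Differentiating \eqref{eq_H} away from collisions, we get
\begin{equation}\label{eq_intertwining}
 D_j\sH g=\bigl(\sA(D_1g,\dots,D_Ng)\bigr)_j,\qquad
 (\sA u)_j=\sH u_j+\frac2N\sum_{i\ne j}\frac{u_j-u_i}{|z_i-z_j|^2}.
\end{equation}
The operator $-\frac{2\pi^2}N\sA$ has the form of a Markov generator. The particles follow \eqref{eq_DBM}, while a walker sits on one of them and jumps from $X_j$ to $X_i$ at rate $\zeta(X_i-X_j)^{-2}$. We use $\sA$ only through pointwise identities, so collisions for $\beta<1$ cause no difficulty. The next statement is the finite $\beta$ counterpart of the preservation of polynomials in \cite{GK}.

\begin{proposition}\label{Proposition_preservation}
Let $h$ be a symmetric Laurent polynomial, let $n\ne0$, and put $u_j=z_j^nh$. Then
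$$
 (\sA u)_j=z_j^n\Bigl(\sH+|n|+\frac{(\alpha-1)n^2}N\Bigr)h+\frac2N\sum_{0<l/n<1}|l|\,z_j^l\,p_{n-l}\,h+\frac{2\alpha n}Nz_j^nD_jh .
$$
\end{proposition}
\begin{proof}
For $h=1$ we have $u_j=\frac1nD_jp_n$. Then \eqref{eq_intertwining} and \eqref{eq_adjoint} give $(\sA u)_j=\frac1ND_jB_n$, which is the desired formula. The general case follows from the product rule
$\sH(z_j^nh)=z_j^n\sH h+h\sH z_j^n+\frac{2\alpha n}Nz_j^nD_jh$.
\end{proof}

\subsection{Diagonalization}
Let $1\le K\le c_*N$, and set $\eta=K/N$. Each $g\in V_K$ is a polynomial in the power sums. By the chain rule, its gradient is a Laurent polynomial in the position of the walker:
\begin{equation}\label{eq_an}
 D_jg=\sum_{0<|n|\le K}z_j^n\,a_ng,\qquad a_ng\in V_{K-|n|}.
\end{equation}
Such an expansion is unique. Indeed, suppose that $\sum_{|n|\le K}z_j^ng_n=0$ for all $j$, with $g_n\in V_K$. Multiplying by $z_j^{-l}/N$ and summing over $j$, we get $g_l=-\frac1N\sum_{n\ne l}p_{n-l}g_n$. Proposition \ref{Proposition_orthogonality} then gives $\|(g_n)\|\le\frac12\|(g_n)\|$.

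Consequently, the $a_n$ are linear operators which do not depend on $K$. They annihilate constants and satisfy
\begin{equation}\label{eq_an_rotation}
 a_nU_x=e^{-\ii\xi_nx}U_xa_n .
\end{equation}
From now on sequences are indexed by $0<|n|\le K$.

\begin{theorem}\label{Theorem_diagonal}
Let $1\le K\le c_*N$, $g,h\in V_K$, and $s\ge0$. Then $\|(a_ng)\|\le C\sqrt K\|g\|$, and
\begin{align}
 \bigl\|(\Lambda_ng-a_ng)\bigr\|&\le C\eta\,\|(a_ng)\|,\label{eq_diag_1}\\
 \Bigl|\langle h,\sH g\rangle-\alpha\sum_n\langle a_nh,a_ng\rangle\Bigr|&\le C\eta\,\|(a_nh)\|\,\|(a_ng)\|,\label{eq_diag_2}\\
 \bigl\|\bigl(a_ne^{-s\sH}g-e^{-s|n|}e^{-s\sH}a_ng\bigr)\bigr\|&\le C\,sK\,\eta\sqrt K\,\|g\|.\label{eq_diag_3}
\end{align}
\end{theorem}
\begin{proof}
By \eqref{eq_an}, $\Lambda_lg=a_lg+\frac1N\sum_{n\ne l}p_{n-l}a_ng$. Thus Proposition \ref{Proposition_orthogonality} gives \eqref{eq_diag_1} with $C=C_0$. By \eqref{eq_H}, $\langle h,\sH g\rangle=\alpha\sum_n\langle a_nh,\Lambda_ng\rangle$, which gives \eqref{eq_diag_2}. Taking $h=g$ and using $C_0\eta\le\frac12$, we get $\frac\alpha2\|(a_ng)\|^2\le\langle g,\sH g\rangle\le CK\|g\|^2$.

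Next, apply $\sA$ to \eqref{eq_an}. On the left we use \eqref{eq_intertwining}. On the right we use Proposition \ref{Proposition_preservation}, and we expand $D_ja_ng$ by \eqref{eq_an} once more. Comparing the coefficients of $z_j^l$, as uniqueness allows, we obtain
$$
 a_l\sH g-(\sH+|l|)a_lg=\frac{(\alpha-1)l^2}Na_lg+\frac{2|l|}N\sum_{n/l>1}p_{n-l}\,a_ng+\frac{2\alpha}N\sum_{n\ne l}n\,a_{l-n}a_ng .
$$
Each of the three sequences on the right has norm at most $CK\eta\sqrt K\|g\|$. For the first this is clear, and for the second it follows from Proposition \ref{Proposition_orthogonality}. For the third, the Cauchy--Schwarz inequality gives
$$
 \sum_l\Bigl\|\sum_{n\ne l}n\,a_{l-n}a_ng\Bigr\|^2\le2K^3\sum_{n,n'}\|a_{n'}a_ng\|^2\le CK^5\|g\|^2 .
$$
Now \eqref{eq_diag_3} follows by differentiating $e^{-(s-u)(\sH+|n|)}a_ne^{-u\sH}g$ in $u$ and integrating over $[0,s]$.
\end{proof}

\section{Local observables on the slow modes}\label{Section_local}

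This section has three parts. We first bound the matrix elements of local observables uniformly in $N$. We then compute their commutators with $a_n$. Finally, we use the commutators to find the size of each harmonic.

\subsection{Energy bounds}
Fix a smooth compactly supported $\chi\ge0$ which equals $1$ on $[-R,R]$ and is at most $1$ everywhere. For $|\xi|\le2\pi$ put
$$
 \psi_\xi(x)=\chi(x)\,\frac{e^{-\ii\xi x}-1}{\ii\xi},\qquad \psi_0(x)=-x\chi(x).
$$
The functions $\chi$, $\psi_\xi$, and $(\psi_\xi-\psi_0)/\xi$ form a bounded subset $\mathcal B$ of $C_c^\infty(\mathbb R)$. Write $\partial_\psi=\sum_j\psi(X_j)\frac\partial{\partial X_j}$. Let $\cO_0$ be the set of \emph{smooth} local observables, with no bound imposed on their derivatives, and let
$$
 \cO_{r+1}=\{F+\partial_\psi G:\ F,G\in\cO_r,\ \psi\in\mathcal B\}.
$$
A function $F\in\cO_r$ depends only on the particles in $[-R,R]$. Hence, for $|n|\le N$,
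\begin{equation}\label{eq_locality}
 \Lambda_0F=\frac1{2\pi\ii}\partial_\chi F,\qquad \Lambda_nF=\Lambda_0F+\frac nN\,\partial_{\psi_{\xi_n}}F,\qquad c_0(F)=\E\,\partial_{\psi_0}F .
\end{equation}

To treat the density, fix a smooth probability density $f_1\le1$ supported in $[-1,1]$. For $0<\tau\le1$ put $f_\tau(x)=\tau^{-1}f_1(x/\tau)$ and $\rho_\tau=S_{f_\tau}$. The function $f_\tau-f_1$ has a primitive $\varphi$ supported in $[-1,1]$, with $|\varphi|\le1$. Therefore $\rho_\tau=S_{f_1}+\partial_\chi S_\varphi\in\cO_1$.

We use the norms $\|g\|_{(b)}=\|(1+\sH/N)^{b/2}g\|$.

\begin{lemma}\label{Lemma_energy}
For each $r$ there are $b$ and $C$ such that $|\langle h,Fg\rangle|\le C\|h\|_{(b)}\|g\|_{(b)}$ for all $F\in\cO_r$ and all smooth symmetric $g,h$.
\end{lemma}
\begin{proof}
Let $\psi\in\mathcal B$, and let $\mathsf T_\psi$ be one of three operators: multiplication by $S_\psi$, $\partial_\psi$, or $\partial_\psi^*$. We claim that for each $b\ge0$
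\begin{equation}\label{eq_tame}
 \|\mathsf T_\psi g\|_{(b)}\le C_b\|g\|_{(b+3)} .
\end{equation}
The lemma follows from this claim. For $r=0$ use $|F|\le(1+S_\chi)^R$. To pass from $r$ to $r+1$ use
$$
 \langle h,(\partial_\psi G)g\rangle=\langle\partial_\psi^*h,Gg\rangle-\langle h,G\,\partial_\psi g\rangle .
$$

For fixed $N$, the operators $\mathsf T_\psi$ and $\sH$ act continuously on smooth symmetric functions, because their singular terms are divided differences. So it suffices to prove \eqref{eq_tame} for Laurent polynomials. We cut the Fourier transform of $\psi$ with the partition of unity $\omega(\cdot-m)$, $m\in\mathbb Z$, and periodize the pieces. This gives $\psi=\sum_m\psi^m$, where $\psi^m$ is a combination of the $e^{\ii\xi_nx}$ with $|n|\le(|m|+1)N$, and for each $A>0$
$$
 |\psi^m(x)|\le C_A(1+|m|)^{-A}(1+x^2)^{-1},\qquad |x|\le N/2 .
$$
Comparison with the Poisson kernel gives $\sum_j(1+X_j^2)^{-1}\le C\Re\bigl(1+2M(e^{-1/N})\bigr)$. Lemma \ref{Lemma_local_law} with $K=N$ gives $\|M(e^{-1/N})h\|\le C\|h\|_{(1)}$. By \eqref{eq_H}, $\E\sum_j|\partial g/\partial X_j|^2\le C\|g\|_{(1)}^2$. Hence, in all three cases,
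\begin{equation}\label{eq_piece}
 |\langle h,\mathsf T_{\psi^m}g\rangle|\le C_A(1+|m|)^{-A}\|h\|_{(1)}\|g\|_{(1)} .
\end{equation}

For $a\ge1$ let $Y_a$ be the span of the $\sJ_\kappa$ with $\sE(\kappa)\le a^2N$. As $\sE$ is convex, $Y_a$ is described by the same condition on the exponents of monomials. By \eqref{eq_adjoint}, $\mathsf T_{\psi^m}$ changes these exponents by vectors of $\ell^1$ norm at most $(|m|+1)N$. The function $\sqrt{\sE}$ is subadditive, so \eqref{eq_energy_bounds} shows that $\mathsf T_{\psi^m}$ maps $Y_a$ into $Y_{a'}$, where $a'=a+C(1+|m|)$. For $g\in Y_a$ we now get from \eqref{eq_piece}
$$
 \|\mathsf T_{\psi^m}g\|_{(b)}\le C_{A,b}(1+|m|)^{-A}(a')^{b+2}\|g\| .
$$
Summing over $m$ with $A=b+4$, we find $\|\mathsf T_\psi g\|_{(b)}\le C_ba^{b+2}\|g\|$. A dyadic decomposition of the spectrum of $\sH$ turns this into \eqref{eq_tame}.
\end{proof}

We attach to an observable the twisted functions $F^{(q)}$, and we measure them by $\cM_{r,q}$:
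$$
 F^{(q)}=(F-\E F)Z^{-q},\qquad \cM_{r,q}(K)=\sup_{F\in\cO_r}\bigl\|\Pi_KF^{(q)}\Pi_K\bigr\| .
$$
If $K\le N$ and $|q|\le2\sqrt N$, then $\sH\le CN$ on $Z^qV_K$ by \eqref{eq_boost}. Lemma \ref{Lemma_energy} implies that in this range
\begin{equation}\label{eq_M_bounded}
 \cM_{r,q}(K)\le C_r .
\end{equation}

\subsection{Commutation relations}
The next statement expresses the fact that the walk attached to a local observable starts near the origin.

\begin{proposition}\label{Proposition_commutation}
Fix $r$. Let $F\in\cO_r$, $q\in\mathbb Z$, $1\le K\le c_*N$, and $g\in V_K$. Put $\sF=\Pi_KF^{(q)}\Pi_K$ and
$$
 v_n=\sF a_ng+q\sF g\quad\text{if }q\ne0,\qquad v_n=\sF a_ng+\frac nNc_0(F)g\quad\text{if }q=0 .
$$
Let $\mu$ be an upper bound for $\|\Pi_{2K}G^{(q)}\Pi_{2K}\|$, where $G$ is $F$ or any $\partial_{\psi_\xi}F$. If $q=0$, assume also that $\mu\ge\eta$. Then for $s\ge0$
\begin{align}
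 \bigl\|(a_n\sF g-\Pi_{K-|n|}v_n)\bigr\|&\le C(1+|q|)\,\eta\,\mu\sqrt K\,\|g\|,\label{eq_comm_1}\\
 \bigl\|\bigl(a_ne^{-s\sH}\sF g-e^{-s|n|}e^{-s\sH}v_n\bigr)\bigr\|&\le C(1+|q|)\bigl[(1+sK)\eta+e^{-sK/2}\bigr]\mu\sqrt K\,\|g\| .\label{eq_comm_2}
\end{align}
For $q=0$ and $g=1$ it is enough that $\mu\ge\eta$ bounds the norms of the vectors $\Pi_{2K}G^{(0)}$.
\end{proposition}
\begin{proof}
We have $a_n\sF g\in V_{K-|n|}$ and $\Lambda_n^*V_{K-|n|}\subset V_K$. Hence
$$
 a_n\sF g=\Pi_{K-|n|}\Bigl[\Lambda_n\bigl(F^{(q)}g\bigr)+(a_n-\Lambda_n)\sF g\Bigr].
$$
The operator $\Lambda_n$ is a derivation, and $\Lambda_nZ^{-q}=-q\frac{p_{-n}}NZ^{-q}$ for all $n$, including $n=0$. With $G_n=\partial_{\psi_{\xi_n}}F$, the identities \eqref{eq_locality} turn the expression in brackets into
\begin{multline*}
 F^{(q)}a_ng+qF^{(q)}g+\frac nN\E[G_n]\,Z^{-q}g\\
 +\Bigl\{(a_n-\Lambda_n)\sF g+F^{(q)}(\Lambda_n-a_n)g+\bigl(\Lambda_0F^{(q)}\bigr)g-qF^{(q)}\frac{p_{-n}}Ng+\frac nNG_n^{(q)}g\Bigr\}.
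\end{multline*}
After projection, each of the five sequences in braces obeys the bound in \eqref{eq_comm_1}. For the first two we use \eqref{eq_diag_1} and $(\Lambda_n-a_n)g\in V_{2K}$. The projection of the third onto $V_K$ is $\Lambda_0\sF g-\sF\Lambda_0g$, of norm at most $2\eta\mu\|g\|$ for each of the $2K$ values of $n$. For the fourth we use Corollary \ref{Corollary_density}, and for the fifth we use $|n|/N\le\eta$.

It remains to look at the term with $\E[G_n]$. If $q\ne0$, then $Z^{-q}g$ is orthogonal to $V_K$, because $K<N/2$. If $q=0$, then $|\E G_n-c_0(F)|\le C|\xi_n|\le C\mu$. This follows from Lemma \ref{Lemma_energy} with $g=h=1$, since $(\psi_\xi-\psi_0)/\xi\in\mathcal B$. We have proved \eqref{eq_comm_1}. When $q=0$ and $g=1$, the second and fourth sequences vanish, and $\mu$ is applied only to the vector $1$.

For \eqref{eq_comm_2} we apply \eqref{eq_diag_3} to $\sF g$, and then \eqref{eq_comm_1}. The projection $\Pi_{K-|n|}$ can be removed because $\|(v_n)\|\le C(1+|q|)\mu\sqrt K\|g\|$ and, by \eqref{eq_energy_bounds},
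$$
 e^{-s|n|}\bigl\|e^{-s\sH}(\Pi_K-\Pi_{K-|n|})\bigr\|\le e^{-sK/2}.\qedhere
$$
\end{proof}

\subsection{Scaling dimensions}
\begin{theorem}\label{Theorem_dimensions}
Fix $r\ge0$, $Q\ge1$, and $0\le\gamma<\alpha Q^2$. For $1\le K\le N$ the following bounds hold.
\begin{enumerate}
 \item $\cM_{r,q}(K)\le Cq^{-2}(K/N)^\gamma$ for $Q\le|q|\le2\sqrt N$.
 \item The vector $\Pi_KF^{(0)}$ has norm at most $CK/N$ for each $F\in\cO_r$.
 \item $\|\Pi_KG^{(0)}\Pi_K\|\le CK/N$ for $G=\rho_\tau$ and $G=\partial_{\psi_\xi}\rho_\tau$, uniformly in $\tau$ and $\xi$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (3) follows from Corollary \ref{Corollary_density}. Indeed, $\partial_{\psi_\xi}\rho_\tau=S_{\psi_\xi f_\tau'}$, and $\int|\psi_\xi f'_\tau|\le\int|xf_1'(x)|\,\d x$.

For (2) we may assume $K\le c_*N$, by \eqref{eq_M_bounded}. We apply \eqref{eq_comm_1} with $q=0$, $g=1$, and $\mu=C$. For $h=\Pi_KF^{(0)}$ it gives $\|(a_nh)\|\le C\eta\sqrt K$, so that $\langle h,\sH h\rangle\le C\eta^2K$ by \eqref{eq_diag_2}. In view of \eqref{eq_energy_bounds}, $\|(\Pi_K-\Pi_{\lfloor K/2\rfloor})F^{(0)}\|\le CK/N$. We sum these bounds while halving $K$ down to $0$, and use $\Pi_0F^{(0)}=0$.

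We turn to (1). The identity
$$
 q\,\Pi_KF^{(q)}\Pi_K=\Pi_K(\Lambda_0F)^{(q)}\Pi_K-\bigl[\Lambda_0,\Pi_KF^{(q)}\Pi_K\bigr]
$$
and \eqref{eq_locality} give $|q|\,\cM_{r,q}\le3\cM_{r+1,q}$. Thus it suffices to prove (1), for all $r$, without the factor $q^{-2}$. For $\gamma=0$ this is \eqref{eq_M_bounded}. We assume the bound for some $\gamma$ and all $r$, and we prove it for any $\gamma'$ with $\gamma<\gamma'<\min(\gamma+1,\alpha Q^2)$. Finitely many such steps reach every exponent below $\alpha Q^2$.

\smallskip
{\bf Step 1: a differential inequality.} Fix $\nu\in(\gamma',\alpha Q^2)$, and fix $\eps\in(0,1)$ such that $(3+\gamma)\eps\le1+\gamma-\gamma'$. We will choose a small $\delta$, then a large $L_0$, and then a small $\lambda$. Take $F\in\cO_r$ and $K_0\ge1$. Our aim is to bound $\Pi_{K_0}F^{(q)}\Pi_{K_0}$. If $K_0>\lambda N/L_0$, then \eqref{eq_M_bounded} suffices. Otherwise, for a unit vector $g\in V_{K_0}$ and $L_0\le L\le\lambda N/K_0$ define
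$$
 f(L)=\bigl\|e^{-s\sH}\,\Pi_{\lfloor c_*N\rfloor}F^{(q)}g\bigr\|^2,\qquad s=\frac LN,\qquad \bar f(L)=\sup_gf(L).
$$
Given $L$, let $K=\lceil NL^{\eps-1}\rceil$. For large $L_0$ we have
$$
 K_0\le K\le c_*N,\qquad L^\eps\le sK\le2L^\eps,\qquad \eta\le2L^{\eps-1}.
$$
Put $h=e^{-s\sH}\Pi_KF^{(q)}g$. By \eqref{eq_energy_bounds} and \eqref{eq_diag_2},
\begin{equation}\label{eq_f_h}
 f\le\|h\|^2+Ce^{-L^\eps},\qquad -Lf'\ge2s\langle h,\sH h\rangle\ge2\alpha(1-C\eta)\,s\,\|(a_nh)\|^2 .
\end{equation}

We now apply \eqref{eq_comm_2}, in which the induction hypothesis allows $\mu=CL^{(\eps-1)\gamma}$. It says that $a_nh$ is close to
$$
 qe^{-s|n|}h+e^{-s|n|}e^{-s\sH}\Pi_KF^{(q)}a_ng .
$$
Since $a_ng\in V_{K_0}$, the second sequence has norm at most $C(K_0\bar f)^{1/2}$. We multiply by $\sqrt s/|q|$ and use $sK_0\le\lambda$:
$$
 \Bigl(s\sum_{0<|n|\le K}e^{-2s|n|}\Bigr)^{1/2}\|h\|\le\frac{\sqrt s}Q\,\|(a_nh)\|+C(\lambda\bar f)^{1/2}+CL^{-\gamma'} .
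$$
The expression in parentheses on the left equals $2s(1-e^{-2sK})/(e^{2s}-1)$. It is at least $1-\delta$ when $L_0$ is large and $\lambda$ is small. We square the inequality, use $(a+b)^2\le(1+\delta)a^2+(1+\delta^{-1})b^2$, and insert \eqref{eq_f_h}. Because $\nu<\alpha Q^2$, for small $\delta$ and large $L_0$ the outcome is
\begin{equation}\label{eq_diff_ineq}
 Lf'+2\nu f\le C_1\bigl(\lambda\bar f+L^{-2\gamma'}\bigr),
\end{equation}
where $C_1$ does not depend on $\lambda$, $q$, or $K_0$.

\smallskip
{\bf Step 2: integration.} Let $B$ be the maximum of $L^{2\gamma'}\bar f(L)$ over our range of $L$. We multiply \eqref{eq_diff_ineq} by $L^{2\nu-1}$ and integrate from $L_0$, where $f\le C$ by \eqref{eq_M_bounded}. Taking the supremum over $g$ and $L$, we get
$$
 B\le CL_0^{2\nu}+\frac{C_1(\lambda B+1)}{2(\nu-\gamma')} .
$$
For small $\lambda$ this implies $B\le C$. Finally, take $L=\lambda N/K_0$. Then $s\sH\le C$ on $V_{K_0}$, and hence $\|\Pi_{K_0}F^{(q)}g\|^2\le Cf(L)\le C(K_0/N)^{2\gamma'}$.
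\end{proof}

\section{Long times: proofs of Theorems \ref{Theorem_two} and \ref{Theorem_main}}\label{Section_proofs}

We first restrict the correlation functions to the slow modes. We then derive differential equations for them and solve these equations. The last subsection deduces the two-time statements.

\subsection{Reduction to the slow modes}\label{Section_reduction}
For $t\ge1$ the operator $P_t$ is bounded from the norm $\|\cdot\|_{(-b)}$ to the norm $\|\cdot\|_{(b)}$, uniformly in $N$. The bound of Lemma \ref{Lemma_energy} passes to rotations of $F$, and by \eqref{eq_harmonic} to its harmonics. Therefore, for $F_j\in\cO_r$ the correlation
\begin{equation}\label{eq_chain}
 \E\prod_jF_j^{[q_j]}(x_j,t_j)=\bigl\langle1,\ F_k^{[q_k]}(x_k)\,P_{t_k-t_{k-1}}\cdots P_{t_2-t_1}\,F_1^{[q_1]}(x_1)\,1\bigr\rangle
\end{equation}
is $O(1)$. The same is true with the $F_j$ in place of their harmonics.

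It suffices to prove Theorems \ref{Theorem_two} and \ref{Theorem_main} when each $F_j$ lies in $\cO_0$ or equals $\rho_\tau$, with amplitudes given by \eqref{eq_amplitudes} and with constants independent of $\tau$. Indeed, the general case follows by approximation at fixed $N$:
\begin{itemize}
\item Convolving a local observable with $f_\tau$ in each variable gives smooth local observables, with $R+1$ in place of $R$. They converge to it in $L^2$ and are uniformly bounded. A change of variables along the flow of $\psi_0$ shows that $c_0(F)=\langle\partial_{\psi_0}^*1,F\rangle$. Hence all the amplitudes converge as well.
\item A correlation function of $\rho_\tau$ is a mollification of the corresponding one for $\rho$. It is bounded uniformly in $\tau$ together with its gradient in the positions, because $\partial_\chi\rho_\tau\in\cO_2$. Hence the correlation functions of $\rho$ are Lipschitz, and the convergence is pointwise. By Proposition \ref{Proposition_amplitudes}, $c_q(\rho_\tau)$ tends to $A_q+O(1/N)$. Since $T\le N$, the last correction fits into the error terms.
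\end{itemize}

Fix a small $\eps>0$. For $T\le L\le L_1:=N^{1+\eps}$ put
$$
 K(L)=\lceil NL^{\eps-1}\rceil,\qquad s_j=\frac{2\pi^2}N\cdot\frac LT\,t_j,\qquad \sigma_j=s_{j+1}-s_j\asymp\frac LN .
$$
Thus $L$ is a parameter which stretches all the times, and $L=T$ is the case of interest. We write $O_*(A)$ for a quantity bounded by $C_\eps L^{C\eps}A$, with $C$ independent of $\eps$. A quantity which is $O(L^{-A})$ for every $A$ is called \emph{negligible}. Since $NL^{\eps-1}\ge1$, we have $K(L)/N=O_*(L^{-1})$ and $\sigma_jK(L)=O_*(1)$, while $e^{-\sigma_jK(L)/4}$ is negligible. Until the end of Section \ref{Section_solution} we assume that $T$ exceeds a constant $T_0$, so that $K(T)\le c_*N$.

In this subsection $L=T$ and $K=K(T)$. Let $\cV=\bigoplus_{|m|\le\sqrt N}Z^mV_K$. The summands are orthogonal, because $|\Lambda_0-m|\le c_*$ on the $m$th one. By \eqref{eq_median}, $\sH/N\ge cT^{\eps-1}$ on the orthogonal complement of $\cV$. Hence we may insert the projection onto $\cV$ next to each $P_t$ in \eqref{eq_chain}, at a negligible cost.

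As a function, $F^{[q]}(0)$ equals $\omega(\Lambda_0-q)(F-\E F)$. Between $Z^mV_K$ and $Z^{m'}V_K$, only the components of $F$ with $|\Lambda_0-(m'-m)|\le2c_*$ contribute. On these components $\omega(\Lambda_0-q)$ is $1$ if $q=m'-m$ and $0$ otherwise. So for $g,h\in V_K$
\begin{equation}\label{eq_blocks}
 \bigl\langle Z^{m'}h,\ F_j^{[q]}(x_j)Z^mg\bigr\rangle=\mathbf 1_{m'=m+q}\;e^{-2\pi\ii qx_j}\,\bigl\langle h,\ U_{x_j}\Pi_KF_j^{(q)}\Pi_KU_{x_j}^{-1}g\bigr\rangle .
\end{equation}
In particular, the compression to $\cV$ of the sum of the harmonics with $|q|\ge Q$ has norm at most $\sum_{Q\le|q|\le2\sqrt N}\cM_{1,q}(K)$. By Theorem \ref{Theorem_dimensions} this is $O_*(T^{-\alpha Q^2})$, and \eqref{eq_tail} follows.

By \eqref{eq_blocks}, the correlation \eqref{eq_chain} is negligible unless $\sum q_j=0$, which we assume from now on. Put $m_l=q_1+\dots+q_l$ and
$$
 \sF_j=U_{x_j}\Pi_KF_j^{(q_j)}\Pi_KU_{x_j}^{-1},\qquad \Delta_j=\begin{cases}\alpha q_j^2,&j\notin I_0,\\1,&j\in I_0.\end{cases}
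$$
Theorem \ref{Theorem_dimensions} shows that if $K=K(L)$, then
\begin{equation}\label{eq_sizes}
 \|\sF_11\|=O_*(L^{-\Delta_1}),\qquad \|\sF_k^*1\|=O_*(L^{-\Delta_k}),\qquad \|\sF_j\|=O_*(L^{-\Delta_j})\quad(1<j<k).
\end{equation}
The corresponding constants $\mu$ in Proposition \ref{Proposition_commutation} obey the same bounds. This is where we need $F_j=\rho_\tau$ for $j\in I_0$ with $1<j<k$.

By \eqref{eq_boost}, the $l$th transition operator in \eqref{eq_chain} acts on $V_K$ as $\exp\bigl(-\sigma_l(\sH+2\alpha m_l\Lambda_0+\alpha m_l^2)\bigr)$. Dropping $\Lambda_0$ changes it by $O_*(T^{-1})$. We conclude that
\begin{equation}\label{eq_reduced}
 \E\prod_jF_j^{[q_j]}(x_j,t_j)=\exp\Bigl(-2\pi\ii\sum_jq_jx_j-\alpha\sum_lm_l^2\sigma_l\Bigr)\,\mathcal C_{I_0}(T)+O_*\bigl(T^{-\Delta(\bq)-1}\bigr).
\end{equation}
Here, for $I\subset I_0$, we set
\begin{equation}\label{eq_CI}
 \mathcal C_I(L)=\bigl\langle1,\ \sF_k\,e^{-\sigma_{k-1}\sH}\cdots e^{-\sigma_1\sH}\,\sF_1\,1\bigr\rangle,
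\end{equation}
with $\sF_j$ replaced by the identity for $j\in I_0\setminus I$. The remaining indices are called \emph{active}. The truncation in \eqref{eq_CI} is $K=K(T)$ for all $L$.

\subsection{Differential equations}
Put $u_j(n)=q_j$ for $j\notin I_0$, and $u_j(n)=c_0(F_j)\,n/N$ for $j\in I_0$. Note that $c_0(F_j)=O(1)$ by Lemma \ref{Lemma_energy}. For $i<j$ define
\begin{equation}\label{eq_G}
 \mathcal G_{ij}(L)=-\alpha\sum_{n\ne0}\frac{u_i(n)u_j(-n)}{|n|}\,e^{\ii\xi_n(x_j-x_i)-|n|(s_j-s_i)} .
\end{equation}
Let $\Delta_I=\alpha\sum q_j^2+|I|$.

\begin{proposition}\label{Proposition_ODE}
For $T\le L\le L_1$ and $I\subset I_0$,
$$
 L\,\mathcal C_I'(L)=\sum_{i<j\ \mathrm{active}}L\,\mathcal G_{ij}'(L)\,\mathcal C_{I\setminus\{i,j\}}(L)+O_*\bigl(L^{-\Delta_I-1}\bigr).
$$
\end{proposition}
\begin{proof}
Applying $L\frac\d{\d L}$ to \eqref{eq_CI} inserts $-\sigma_l\sH$ into the $l$th exponential and sums over $l$. After differentiating, we lower the truncation from $K(T)$ to $K=K(L)$ on both sides of the desired identity. By \eqref{eq_energy_bounds} and \eqref{eq_M_bounded} the cost is negligible. We cut the product at $\bar s_l=\frac12(s_l+s_{l+1})$ and put
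$$
 \Psi_l^I=e^{-\sigma_l\sH/2}\,\sF_l\,e^{-\sigma_{l-1}\sH}\cdots\sF_11,\qquad
 \Phi_l^I=e^{-\sigma_l\sH/2}\,\sF_{l+1}^*\,e^{-\sigma_{l+1}\sH}\cdots\sF_k^*1 .
$$
Let $\Delta'$ and $\Delta''$ be the sums of $\Delta_j$ over the active $j\le l$ and $j>l$, so that $\Delta'+\Delta''=\Delta_I$. By \eqref{eq_sizes}, $\|\Psi_l^I\|=O_*(L^{-\Delta'})$ and $\|\Phi_l^I\|=O_*(L^{-\Delta''})$. Hence \eqref{eq_diag_2} gives
\begin{equation}\label{eq_Sugawara}
 L\,\mathcal C_I'=-\alpha\sum_{l=1}^{k-1}\sigma_l\sum_{0<|n|\le K}\bigl\langle a_n\Phi_l^I,\,a_n\Psi_l^I\bigr\rangle+O_*\bigl(L^{-\Delta_I-1}\bigr).
\end{equation}

We move $a_n$ through the factors of $\Psi_l^I$ until it annihilates the vector $1$. At an active index we use \eqref{eq_comm_2} together with \eqref{eq_an_rotation}, and at an inactive one we use \eqref{eq_diag_3}. Each error is multiplied by the factors already passed, which are controlled by \eqref{eq_sizes}. The operator $\sF_j^*$ corresponds to the same real observable with $-q_j$ in place of $q_j$, so $\Phi_l^I$ is treated in the same way. We obtain
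\begin{align*}
 a_n\Psi_l^I&=\sum_{i\le l\ \mathrm{active}}u_i(n)\,e^{-\ii\xi_nx_i-|n|(\bar s_l-s_i)}\,\Psi_l^{I\setminus\{i\}}+r_n',\\
 a_n\Phi_l^I&=-\sum_{j>l\ \mathrm{active}}u_j(-n)\,e^{-\ii\xi_nx_j-|n|(s_j-\bar s_l)}\,\Phi_l^{I\setminus\{j\}}+r_n'',
\end{align*}
where $\|(r_n')\|=O_*(\sqrt KL^{-\Delta'-1})$ and $\|(r_n'')\|=O_*(\sqrt KL^{-\Delta''-1})$. The main terms have norms $O_*(\sqrt KL^{-\Delta'})$ and $O_*(\sqrt KL^{-\Delta''})$. Indeed, when an index of $I$ is removed, the lost factor $L^{-1}$ is restored by $|u_i(n)|\le CK/N$.

We substitute these expressions into \eqref{eq_Sugawara}. Since $\sigma_lK=O_*(1)$, the remainders contribute $O_*(L^{-\Delta_I-1})$. In the main term, $\langle\Phi_l^{I\setminus\{j\}},\Psi_l^{I\setminus\{i\}}\rangle=\mathcal C_{I\setminus\{i,j\}}$ and $\sum_{i\le l<j}\sigma_l=s_j-s_i$. Thus the coefficient of $\mathcal C_{I\setminus\{i,j\}}$ is
$$
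 \alpha(s_j-s_i)\sum_{0<|n|\le K}u_i(n)u_j(-n)\,e^{\ii\xi_n(x_j-x_i)-|n|(s_j-s_i)} .
$$
The terms with $|n|>K$ add a negligible amount. With them included, this is $L\,\mathcal G_{ij}'(L)$.
\end{proof}

\subsection{Proof of Theorem \ref{Theorem_main}}\label{Section_solution}
Take commuting variables $y_j$ with $y_j^2=0$ for $j\in I_0$, and put $y_j=1$ for the other $j$. Define
$$
 \mathcal C=\sum_{I\subset I_0}\mathcal C_I\,y^I,\qquad y^I=\prod_{j\in I}y_j,\qquad \mathcal G=\sum_{i<j}\mathcal G_{ij}\,y_iy_j .
$$
Proposition \ref{Proposition_ODE} says that $L\,\mathcal C'=L\,\mathcal G'\,\mathcal C+\mathcal R$, where the coefficient of $y^I$ in $\mathcal R$ is $O_*(L^{-\Delta_I-1})$. Therefore
\begin{equation}\label{eq_Duhamel}
 \mathcal C(T)=e^{\mathcal G(T)-\mathcal G(L_1)}\,\mathcal C(L_1)-\int_T^{L_1}e^{\mathcal G(T)-\mathcal G(L)}\,\mathcal R(L)\,\frac{\d L}L .
\end{equation}

Let us bound the exponential. If exactly one of $i,j$ lies in $I_0$, then \eqref{eq_G} gives $|\mathcal G_{ij}(L)|\le C/L$. If both do, then $|\mathcal G_{ij}(L)|\le C/L^2$. If neither does, then
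$$
 \mathcal G_{ij}(L)=2\alpha q_iq_j\ln\bigl|1-e^{\ii\xi_1(x_j-x_i)-(s_j-s_i)}\bigr| .
$$
Since $|x_j-x_i|\le\Theta T$, the argument of the logarithm is comparable to $\min(1,L/N)$. Also $2\sum_{i<j}q_iq_j=-\sum q_j^2$. Hence the coefficient of $y^I$ in $e^{\mathcal G(T)-\mathcal G(L)}$ is at most
$$
 C\,(L/T)^{\alpha\sum q_j^2}\;T^{-|I|}.
$$
For $k=2$ this bound holds for all positions, because $|1-e^{\ii\varphi-s}|/(1-e^{-s})$ is non-increasing in $s$. It follows that the coefficient of $y^{I_0}$ in the integral in \eqref{eq_Duhamel} is at most
$$
 C_\eps T^{-\Delta(\bq)}\int_T^\infty L^{-2+C\eps}\,\d L\le C_\eps T^{-\Delta(\bq)-1+C\eps}.
$$

At $L=L_1$ we have $\sigma_l\ge N^\eps$. Up to errors $O(e^{-N^\eps/2})$, each $e^{-\sigma_l\sH}$ in \eqref{eq_CI} is the projection onto constants, $\mathcal G(L_1)=0$, and
$$
 \mathcal C(L_1)=\prod_{j\notin I_0}\E F_j^{(q_j)}=N^{-\alpha\sum q_j^2}\prod_{j\notin I_0}c_{q_j}(F_j).
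$$
The coefficients of $e^{\mathcal G(T)}$ grow at most polynomially in $N$, so these errors can be ignored.

It remains to evaluate $\mathcal G(T)$. For $L=T$,
$$
 -\alpha\sum_{n\ne0}\frac{e^{\ii\xi_n(x_j-x_i)-|n|(s_j-s_i)}}{|n|}=2\alpha\ln\bigl|2\pi\zeta(w_j-w_i)\bigr|-2\alpha\ln N-\alpha(s_j-s_i).
$$
The factor $n/N$ in $u_i(n)$ is produced by $\frac\ii{2\pi}\partial_{x_i}$, and the factor $-n/N$ in $u_j(-n)$ by $\frac\ii{2\pi}\partial_{x_j}$. Thus the first term on the right leads to \eqref{eq_W}, with $y_j$ replaced by $c_0(F_j)y_j$. The other two terms, multiplied by $q_iq_j$ and summed over $i<j$, give
$$
 \alpha\ln N\sum_jq_j^2+\alpha\sum_lm_l^2\sigma_l .
$$
They cancel the power of $N$ in $\mathcal C(L_1)$ and the real exponential in \eqref{eq_reduced}. As $\eps$ is arbitrary, \eqref{eq_main} is proved for $T\ge T_0$.

So far we have not used any bound on $c_q(F)$ for $q\ne0$. To get one, apply \eqref{eq_main} with $k=2$, $F_1=F_2=F$, $\bq=(q,-q)$, $x_1=x_2$, and $t_2-t_1=T=T_0$. The left-hand side and the error are $O(1)$, while the main term is $|c_q(F)|^2$ times a number bounded away from $0$. Hence $c_q(F)=O(1)$. For $T\le T_0$ all terms of \eqref{eq_main} and \eqref{eq_tail} are now $O(1)$, and the proof is complete. \qed

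\subsection{Proofs of Theorem \ref{Theorem_two} and Corollary \ref{Corollary_mixing}}
\begin{proof}[Proof of Theorem \ref{Theorem_two}]
We may assume that $T=t\ge T_0$. By Section \ref{Section_reduction}, up to a negligible error the covariance is the sum of the contributions of the spaces $Z^qV_K$ with $|q|\le\sqrt N$. Those with $|q|\ge2$ add up to at most $\sum\cM_{1,q}(K)^2=O_*(t^{-8\alpha})$. Those with $q=0,\pm1$ are given by \eqref{eq_main} with $\bq=(q,-q)$. Their errors are $O_*(t^{-3})$ and $O_*(t^{-2\alpha-1})$. Finally, \eqref{eq_W} gives
$$
 \mathcal W_{(0,0)}=-\frac\alpha{2\pi^2}\Re\frac1{\zeta^2},\qquad \mathcal W_{(\pm1,\mp1)}=|2\pi\zeta|^{-2\alpha},
$$
and $c_{-1}=\overline{c_1}$ for real observables.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Corollary_mixing}]
Take $R\ge r$. For $x=0$ and $1\le t\le N$ the number $\zeta$ is purely imaginary and $|\zeta|\asymp t$. The upper bound is Theorem \ref{Theorem_two} applied to indicators.

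For the lower bound, take a smooth nonzero $f$ with $0\le f\le1$, supported where $|x|\le\min(r,\frac18)$. By Proposition \ref{Proposition_amplitudes}, $c_0(S_f)$ and $|c_1(S_f)|$ are bounded away from $0$. Put $F=\min(S_f,a)$. Then $a(S_f-F)$ lies between $0$ and $\mathcal N_R^2$, so it is a local observable and its amplitudes are $O(1)$ uniformly in $a$. Hence for a large constant $a$ both $c_0(F)$ and $|c_1(F)|$ are bounded away from $0$. With $G=F$ and $x=0$, both main terms of \eqref{eq_two} are positive. Therefore
$$
 \Cov\bigl(F(0,0),F(0,t)\bigr)\ge c\,t^{-\min(2,4/\beta)}
$$
for all $t\le N$ exceeding a constant. The left-hand side is non-increasing in $t$, so the bound extends to $t\ge1$. Writing $F=\int_0^a\mathbf 1_{F>u}\,\d u$, we find two events whose covariance is at least $a^{-2}$ times this one.
\end{proof}

\section{Appendix: amplitudes of the density}

\begin{proposition}\label{Proposition_amplitudes}
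Fix $q\in\mathbb Z$. For a smooth function $f$ supported in $[-R,R]$, the amplitudes \eqref{eq_amplitudes} of $S_f$ are
$$
 c_q(S_f)=\bigl(A_q+O(N^{-1})\bigr)\int f(x)e^{-2\pi\ii qx}\,\d x,
$$
and the term $O(N^{-1})$ does not depend on $f$.
\end{proposition}
\begin{proof}
For $q=0$ we have $c_0(S_f)=-\int xf'(x)\,\d x=\int f$. By conjugation it remains to treat $q\ge1$. Rotation invariance gives
$$
 \E\bigl[S_fZ^{-q}\bigr]=\frac1N\,\E\bigl[p_{qN}Z^{-q}\bigr]\int f(x)e^{-2\pi\ii qx}\,\d x .
$$
We use the binomial formula for Jack polynomials, which is the Cauchy identity combined with the principal specialization \cite[Chapter VI, Section 10]{Mac}:
$$
 \prod_{j=1}^N(1-z_j)^{-a}=\sum_\lambda\ \sJ_\lambda\prod_{(i,j)\in\lambda}\frac{\alpha a+\alpha(j-1)-(i-1)}{\alpha(\lambda_i-j+1)+\lambda_j'-i}\,.
$$
The sum runs over partitions with at most $N$ rows, and $\lambda'$ is the transposed partition. The derivative of the left-hand side at $a=0$ is $\sum_{n\ge1}p_n/n$. For the rectangle $\lambda=(q,\dots,q)$ with $N$ rows we have $\sJ_\lambda=(-1)^{q(N-1)}Z^q$, which has norm $1$. Writing $(a)_N=a(a+1)\cdots(a+N-1)$, we get from orthogonality
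$$
 \frac1N\,\E\bigl[p_{qN}Z^{-q}\bigr]=(-1)^{q-1}\,q\alpha\,(N-1)!\;\frac{\prod_{j=1}^{q-1}(-\alpha j)_N}{\prod_{j=1}^q(\alpha j)_N}\,.
$$
Since $(a)_N=(N-1)!\,N^a\bigl(1/\Gamma(a)+O(N^{-1})\bigr)$, the right-hand side equals
$$
 N^{-\alpha q^2}\Biggl((-1)^{q-1}q\alpha\,\frac{\prod_{j=1}^q\Gamma(\alpha j)}{\prod_{j=1}^{q-1}\Gamma(-\alpha j)}+O(N^{-1})\Biggr)=N^{-\alpha q^2}\bigl(A_q+O(N^{-1})\bigr).\qedhere
$$
\end{proof}

\end{document}
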